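\documentclass[11pt,a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label=\alph*)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\0}{\mathbf o}
\newcommand{\1}{\mathbf 1}
\newcommand{\ac}{\alpha_{\mathsf c}}
\newcommand{\au}{\alpha_{\mathsf u}}
\newcommand{\as}{\alpha_{\#}}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bZ}{\mathbf Z}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\piv}{piv}

\title{Non-uniqueness of the infinite cluster for Poisson Zoos and Loop Soup Percolation on nonamenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

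\begin{document}
\maketitle

\begin{abstract}
We prove the analogue of the Benjamini--Schramm non-uniqueness conjecture for percolation models with unbounded range of dependence. On every nonamenable unimodular transitive graph, and in particular on every nonamenable Cayley graph, the random walk loop soup has infinitely many infinite clusters for an interval of intensities. The same holds for every irreducible Poisson zoo whose animals have a finite volume moment of some order larger than two. This includes finitary random interlacements, discrete Boolean models, and long-range percolation with an arbitrary summable kernel. We obtain these results by showing that the critical two-point function is a bounded operator on $\ell^2$. The main tool is a counting estimate for concatenations of finite clusters, which also gives sharpness of the phase transition and the value one for the susceptibility exponent.
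\end{abstract}

\noindent\textbf{MSC:} 60K35, 82B43, 20P05.\\
\textbf{Keywords:} Poisson zoo, loop soup, nonamenable graph, uniqueness threshold.

\section{Introduction}

Percolation on a nonamenable graph can have two phase transitions, one at which infinite clusters appear and a later one at which they merge. Benjamini and Schramm \cite{BS96} conjectured that for Bernoulli percolation the two are distinct on every nonamenable quasi-transitive graph. This was proved for suitable generating sets of nonamenable groups \cite{PSN00}, for hyperbolic and for nonunimodular graphs \cite{Hut19,Hut20}, and for acylindrically hyperbolic groups \cite{CS25}. A proof for Bernoulli bond percolation in full generality is given in the recent preprint \cite{OAI26}.

In this article we answer the same question for models in which connections are made by random sets of unbounded size. The standard example is the random walk loop soup \cite{LL13,CS16}, a Poisson collection of closed random walk trajectories. Others are Bowen's finitary random interlacements \cite{Bow19} and the worms of R\'ath and Rokob \cite{RR22}. All of them are \emph{Poisson zoos} \cite{RR22,PR25}: finite sets, called animals, are placed on the graph according to an invariant Poisson process, and overlapping animals form clusters.

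Much less is known about these models on nonamenable graphs. Bowen \cite{Bow19} found infinitely many infinite clusters in finitary random interlacements with long walks and low intensity. Pete and Rokob \cite{PR25} studied zoos with infinite second volume moment. They also constructed a zoo on $\mathbb T_d\times\mathbb Z^5$ with finite first moment whose occupied set has a \emph{unique} infinite cluster at every positive intensity, so nonamenability alone does not separate the two transitions. For zoos, the finiteness of the mean cluster size throughout the subcritical phase also requires proof. On regular trees it was recently established for the loop soup in \cite{MS26}, and for zoos with finite second moment in \cite{BDKM26}.

We show that a volume moment of any order larger than two suffices for a non-uniqueness phase on every nonamenable unimodular transitive graph. No assumption is made on the shape or the diameter of the animals. Following Hutchcroft \cite{Hut19}, we regard the connection probabilities as an operator on $\ell^2$ and prove that it stays bounded at the critical point.

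The proof rests on a counting argument. We join many finite clusters end to end, separated by spacers which keep them from colliding. The result is again a finite cluster. Its probability is essentially the product of the probabilities of the parts, and we can bound the number of ways to cut it back into these parts. If some family of clusters had too much mass compared with this number, the long cluster would be a better spacer than the one we started with. Repeating the improvement would lead to a contradiction. We apply the resulting bound twice. The first application determines the growth of the mean cluster size. The second shows that an unbounded critical operator would supply a family with too much mass.

Section~\ref{sec:MR} defines the model, states the general results and describes the ideas that we take from earlier work. Section~\ref{sec:LS} applies the results to the loop soup and to other examples. Section~\ref{sec:proofs} proves the general theorems.

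\section{Models and results}\label{sec:MR}

Let $G=(V,E)$ be an infinite, connected, locally finite graph with a root $\0$. We assume throughout that $G$ is \emph{nonamenable}, that is, $\inf|\partial_E S|/|S|>0$ over finite non-empty $S\subset V$. We also fix a closed, transitive, \emph{unimodular} group $\Gamma$ of automorphisms of $G$. Unimodularity is equivalent to the mass transport principle
\begin{equation}\label{eq:mtp}
\sum_{x\in V}K(\0,x)=\sum_{x\in V}K(x,\0)
\end{equation}
for all $\Gamma$-invariant $K:V\times V\to[0,\infty]$; see \cite[Chapter 8]{LP16}. Every Cayley graph of a finitely generated nonamenable group is an example.

An \emph{animal} is a finite subset of $V$ with at least two elements. It need not be connected in $G$. Let $\mu$ be a $\Gamma$-invariant non-negative function on the set of animals. In the \emph{Poisson zoo} of intensity $\alpha\mu$, each animal $A$ receives an independent Poisson number of copies with mean $\alpha\mu(A)$. We call $A$ \emph{open} if this number is positive, which happens with probability $p_A:=1-e^{-\alpha\mu(A)}$. Zoos of different intensities are coupled monotonically by superposition.

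A \emph{chain} from $x$ to $y$ is a finite sequence of animals in which consecutive ones intersect, the first contains $x$ and the last contains $y$. We write $x\leftrightarrow y$ if $x=y$ or if there is a chain of open animals from $x$ to $y$. The cluster of $x$ is $C(x):=\{y:x\leftrightarrow y\}$. When the animals are the vertex sets of connected subgraphs, these are the clusters of the union of their edge sets, as in \cite{BDKM26}.

We call $\mu$ \emph{irreducible} if any two vertices are joined by a chain of animals of positive $\mu$-mass. Our tail assumption is
\begin{equation}\label{eq:moment}
\sum_{A\ni\0}|A|^{1+\eta}\mu(A)<\infty\qquad\text{for some }\eta\in(0,1].
\end{equation}
An animal covering a given vertex is size-biased, so \eqref{eq:moment} corresponds to a volume moment of order $2+\eta$; see \eqref{eq:rooted}.

The two-point function, the susceptibility and the percolation probability are
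\[
T_\alpha(x,y):=\P_\alpha(x\leftrightarrow y),\qquad
\chi(\alpha):=\E_\alpha|C(\0)|,\qquad
\theta(\alpha):=\P_\alpha(|C(\0)|=\infty).
\]
We write $\|\cdot\|_q$ for the operator norm on $\ell^q(V)$ and abbreviate $\|\cdot\|:=\|\cdot\|_2$. The critical parameters to be compared are
\begin{align*}
\as&:=\sup\{\alpha:\chi(\alpha)<\infty\},&
\ac&:=\sup\{\alpha:\theta(\alpha)=0\},\\
\alpha_{2\to2}&:=\sup\{\alpha:\|T_\alpha\|<\infty\},&
\au&:=\inf\{\alpha:\text{a.s.\ exactly one cluster is infinite}\},
\end{align*}
with $\inf\varnothing=\infty$. Our main result separates $\ac$ from $\au$.

\begin{theorem}\label{thm:main}
Let $\mu$ be irreducible and satisfy \eqref{eq:moment}.
\begin{enumerate}
\item\label{item:bounded} The operator $T_{\ac}$ is bounded on $\ell^q(V)$ for every $q\in(1,\infty)$.
\item\label{item:gap} We have
\[
0<\ac<\alpha_{2\to2}\le\au,
\]
and for every $\alpha\in(\ac,\alpha_{2\to2})$ there are almost surely infinitely many infinite clusters.
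\end{enumerate}
\end{theorem}

In particular, the triangle diagram $T_{\ac}^3(\0,\0)$ is finite. The proof requires information on the first transition, which we obtain by the same method.

\begin{theorem}\label{thm:sharp}
Let $\mu$ be irreducible and satisfy \eqref{eq:moment}. Then $\as=\ac\in(0,\infty)$, $\theta(\ac)=0$, and
\[
\chi(\alpha)=(\ac-\alpha)^{-1+o(1)}\qquad\text{as }\alpha\uparrow\ac.
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The closest earlier result is that of \cite{OAI26} for nearest-neighbor Bernoulli bond percolation, and we take two ideas from there. One is to glue finite pieces of clusters so as to improve a kernel of small operator norm, using pivotal edges to control the multiplicity. The other is to penalize pivotal random walk corridors, which affects the row sums of the two-point function much more than its norm.

In \cite{OAI26} these two steps are linked by bounds on critical moments, a decision-tree inequality and a bound on the triangle diagram, and sharpness is an input. Here both are contained in Proposition~\ref{prop:kraft}, and the intermediate estimates are not needed. This is what allows us to treat unbounded, heavy-tailed animals. We do not use any result of \cite{OAI26}, so we also obtain a short proof of its unimodular transitive case.

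\item On regular trees, the equality $\as=\ac$ was proved in \cite{BDKM26} under \eqref{eq:moment} with $\eta=0$. We use the overlap kernel of that paper, and the case $q=1$ of Lemma~\ref{lem:sprinkle} below is the integrated form of its Aizenman--Newman inequality. The operator version for Bernoulli percolation is \cite[Lemma 2.4]{Hut19}.
\end{enumerate}
\end{remark}

The proofs of both theorems are deferred to Section~\ref{sec:proofs}.

\section{Loop soups and further examples}\label{sec:LS}

Let $\Delta$ be the degree of $G$ and let $\kappa\ge0$. Give each closed nearest-neighbor path $(x_0,\dots,x_n=x_0)$ with $n\ge2$ the mass $n^{-1}(\Delta(1+\kappa))^{-n}$. The \emph{random walk loop soup} with killing $\kappa$ is the Poisson process with $\alpha$ times this intensity, and its clusters are those formed by the edges that the loops traverse \cite{LL13,CS16}. They are the clusters of the zoo in which $\mu(A)$ is the total mass of the closed paths with vertex set $A$.

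A second construction starts from a random finite set $H\ni\0$ whose law is invariant under the stabilizer of $\0$. Write $H_x$ for its translate to $x$, and place a Poisson$(\alpha)$ number of independent copies of $H_x$ at every $x\in V$. This is the zoo with $\mu(A)=\sum_x\P(H_x=A)$. If $H$ is the range of a simple random walk of independent random length, we obtain \emph{worms}. A geometric length gives \emph{finitary random interlacements}. If $H$ is a ball of random radius, we obtain the \emph{discrete Boolean model}.

\begin{theorem}\label{thm:examples}
On every nonamenable unimodular transitive graph, the conclusions of Theorems~\ref{thm:main} and~\ref{thm:sharp} hold for:
\begin{enumerate}
\item the random walk loop soup with any killing $\kappa\ge0$;
\item worms and discrete Boolean models with $\P(|H|\ge2)>0$ and $\E|H|^{2+\eta}<\infty$ for some $\eta>0$, and in particular finitary random interlacements of any positive mean length;
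\item long-range percolation in which $\{x,y\}$ is open with probability $1-e^{-\alpha J(x,y)}$, for any symmetric, invariant, irreducible $J$ with $\sum_yJ(\0,y)<\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
Our argument leaves open the case $\eta=0$ of \eqref{eq:moment}, because we need typical clusters to have volume polynomial in $\chi$. It also uses unimodularity. We do not treat the metric graph loop soup, or the site convention of \cite{RR22,PR25} in which disjoint but adjacent animals are connected as well.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
\emph{Part a).} The loops of length two make $\mu$ irreducible. A closed path of length $n$ through $\0$ is one of at most $n$ cyclic shifts of a path starting at $\0$. The total mass of these paths is therefore at most the $n$-step return probability $p_n(\0,\0)$ of simple random walk. This decays exponentially by nonamenability \cite[Chapter 6]{LP16}, so
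\[
\sum_{A\ni\0}|A|^2\mu(A)\le\sum_{n\ge2}n^2p_n(\0,\0)<\infty.
\]

\emph{Part b).} Each neighbor of $\0$ belongs to $H$ with positive probability, which gives irreducibility. By \eqref{eq:mtp},
\begin{equation}\label{eq:rooted}
\sum_{A\ni\0}|A|^{1+\eta}\mu(A)\le\sum_x\E\big[|H_x|^{1+\eta}\1\{\0\in H_x\}\big]=\E|H|^{2+\eta}.
\end{equation}

\emph{Part c).} All animals have two elements, so \eqref{eq:moment} is the summability of $J$.
\end{proof}

\section{Analysis of Poisson zoos on nonamenable graphs}\label{sec:proofs}

From now on $\mu$ is irreducible and satisfies \eqref{eq:moment}. Subsection~\ref{sec:prelim} collects preliminary estimates, and Subsection~\ref{sec:concat} proves the counting estimate. Subsections~\ref{sec:sharp} and~\ref{sec:bounded} deduce Theorems~\ref{thm:sharp} and~\ref{thm:main}. Constants $C,C_0,C_1$ depend only on $G$, $\Gamma$, $\mu$ and $\eta$, and $C$ may change from line to line. The states of the animals are independent, so the Harris inequality and the BK inequality \cite{BK85} apply to them.

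\subsection{Kernels and preliminary estimates}\label{sec:prelim}

A \emph{kernel} is a $\Gamma$-invariant function $K:V\times V\to[0,\infty)$. Inequalities between kernels are entrywise. The \emph{mass} and \emph{trace} of $K$ are $|K|:=\sum_yK(\0,y)$ and $\tr K:=K(\0,\0)$. By \eqref{eq:mtp}, the column sums of $K$ also equal $|K|$, and $\tr(KK')=\tr(K'K)$. Hence
\[
\tr K\le\|K\|\le|K|.
\]
Mass is multiplicative, and all three quantities are monotone in $K$. Put
\[
\mu_0:=\sum_{A\ni\0}\mu(A),\qquad W(x,y):=\sum_{A\ni x,y}\mu(A),\qquad C_*:=|W|.
\]
Both $\mu_0$ and $C_*$ are finite by \eqref{eq:moment}.

There are finitely many orbits of edges of $G$. By irreducibility, we can therefore fix finitely many orbits of animals of positive mass whose chains connect $V$. We call these animals \emph{elementary}. Let $b$ be their maximal size and $D<\infty$ the number of them containing a given vertex. Let $d(x,y)$ be the minimal length of a chain of elementary animals from $x$ to $y$, with $d(x,x)=0$.

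A \emph{route} of length $r\ge1$ is a sequence $(x_0,A_1,x_1,\dots,A_r,x_r)$ with $A_j$ elementary and $x_{j-1},x_j\in A_j$. At most $e^{Cr}$ routes of length $r$ use a given animal. In a \emph{random route}, $A_j$ is uniform among the elementary animals containing $x_{j-1}$, and $x_j$ is uniform in $A_j$. The vertices $x_j$ form a random walk with kernel
\[
P(x,y):=\sum_{A\ni x,y\text{ elementary}}\frac1{D|A|}.
\]
This kernel is symmetric and positive semidefinite, and some power of it is bounded below on the edges of $G$. By nonamenability and Cheeger's inequality \cite[Chapter 6]{LP16},
\[
\rho:=\|P\|\in(0,1).
\]

We first bound the effect of raising the intensity.

\begin{lemma}[Sprinkling]\label{lem:sprinkle}
Let $0\le\alpha<\beta$ and $q\in[1,\infty]$. If $(\beta-\alpha)C_*\|T_\alpha\|_q<1$, then
\[
\|T_\beta\|_q\le\frac{\|T_\alpha\|_q}{1-(\beta-\alpha)C_*\|T_\alpha\|_q}.
\]
\end{lemma}

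\begin{proof}
Write the zoo at level $\beta$ as the union of independent zoos at levels $\alpha$ and $\beta-\alpha$. A connection is realized by a chain of distinct animals. Cut this chain at the animals that are not open at level $\alpha$. The remaining connections occur disjointly, so the BK inequality gives
\[
T_\beta\le\sum_{j\ge0}T_\alpha\big((\beta-\alpha)WT_\alpha\big)^j.
\]
The claim follows because $\|W\|_q\le C_*$.
\end{proof}

For $q=1$ the lemma says that $1/\chi$ is $C_*$-Lipschitz. Since $\chi(0)=1$, we get $\as\ge1/C_*$ and
\begin{equation}\label{eq:chilower}
\chi(\alpha)\ge\frac1{C_*(\as-\alpha)}\qquad(\alpha<\as).
\end{equation}

We will need to record the animals inside a cluster. A \emph{block} $\bB$ is a finite non-empty vertex set $V(\bB)$ together with a family of animals contained in $V(\bB)$ whose chains connect it. A single vertex without animals is a block. We put $|\bB|:=|V(\bB)|$. If $C(x)$ is finite, it forms a block $\bC(x)$ with its open animals. Functions of blocks are set to zero on infinite clusters.

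The next lemma says that a kernel of small norm is likely to leave a finite cluster, however large the cluster is. It is a version of Schramm's lemma; see \cite{Koz11}.

\begin{lemma}\label{lem:escape}
Let $\varphi\ge0$ be an invariant function of blocks with $\E_\alpha[\varphi(\bC(\0))]<\infty$, and put $F_\varphi(x,y):=\E_\alpha[\varphi(\bC(x))\1\{x\leftrightarrow y\}]$. Then for every kernel $Q$ with $\|Q\|<\infty$,
\[
\tr(F_\varphi Q)\le\|Q\|\,\E_\alpha[\varphi(\bC(\0))].
\]
\end{lemma}

\begin{proof}
By \eqref{eq:mtp}, the root may be replaced by a uniform vertex of its cluster. Thus
\[
\tr(F_\varphi Q)=\E_\alpha\Big[\varphi(\bC(\0))\sum_{z\in C(\0)}Q(z,\0)\Big]
=\E_\alpha\Big[\varphi(\bC(\0))\frac{\langle\1_{C(\0)},Q\1_{C(\0)}\rangle}{|C(\0)|}\Big],
\]
and the fraction is at most $\|Q\|$.
\end{proof}

We now adapt the argument of Benjamini, Lyons, Peres and Schramm \cite{BLPS99} to zoos, using the counting of Burton and Keane \cite{BK89}.

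\begin{lemma}\label{lem:theta}
We have $\ac<\infty$ and $\theta(\ac)=0$.
\end{lemma}

\begin{proof}
For $\alpha<\ac$, Lemma~\ref{lem:escape} with $\varphi=1$ gives $\tr(T_\alpha P^j)\le\rho^j$. Since $\tr(T_\alpha P)\to1$ as $\alpha\to\infty$, it follows that $\ac<\infty$. The bound extends to $\alpha=\ac$ because $T_\alpha\uparrow T_{\ac}$ as $\alpha\uparrow\ac$.

Suppose that $\theta(\ac)>0$, and choose $j$ with $3\rho^j<\theta(\ac)^3$. Averaging over the positions of the $P$-walk at times $0,j,2j$, we find three vertices whose pairwise connection probabilities at $\ac$ sum to at most $3\rho^j$. By the Harris inequality, they lie in three distinct infinite clusters with positive probability.

Fix a block $\mathbf S$ of elementary animals containing these vertices. Call a translate of $\mathbf S$ a \emph{fork} if all its animals are open at level $\ac$ and, once they are closed, at least three infinite clusters meet its vertex set. These two requirements are independent and have positive probability. Give the translates independent uniform labels, and retain a fork if its label is smaller than those of all other translates that meet it. The retained forks are vertex-disjoint and cover $\0$ with positive probability.

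Let $\alpha<\ac$ and let $\bC$ be a cluster at level $\alpha$. Let $U$ be the set of its vertices that lie in an animal which is open at level $\ac$ but not at level $\alpha$. We claim that at most $|U|$ retained forks have all their animals in $\bC$. Each of the three infinite clusters of such a fork contains a vertex of $U$, since it must leave the finite block $\bC$. In the vertex--animal incidence graph of $\bC$, attach a new leaf to each vertex of $U$, contract each of these forks to a point, and take a minimal tree containing the new leaves. Each contracted fork separates three of the leaves from one another, so it has degree at least three in this tree. The tree has $|U|$ leaves, which proves the claim.

By \eqref{eq:mtp}, the probability that $\0$ lies in a retained fork whose animals are all open at level $\alpha$ is thus at most $|\mathbf S|\mu_0(\ac-\alpha)$. Letting $\alpha\uparrow\ac$ gives a contradiction.
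\end{proof}

The assumption $\eta>0$ enters only through the following variant of the tree-graph bound of Aizenman and Newman \cite{AN84}.

\begin{lemma}\label{lem:size}
For $\alpha<\as$ and $h\in(0,1]$,
\[
\E_\alpha\big[|C(\0)|(1-e^{-h|C(\0)|})\big]\le C\chi(\alpha)^3h^\eta.
\]
In particular, $\E_\alpha[|C(\0)|\1\{|C(\0)|>n\}]\le C\chi(\alpha)^3n^{-\eta}$ for $n\ge1$.
\end{lemma}

\begin{proof}
Color each vertex green independently with probability $1-e^{-h}$. A given vertex is connected to a green one with probability at most $h\chi$. The left-hand side is the sum over $y$ of the probability that $C(\0)$ contains $y$ and a green vertex. The term $y=\0$ is at most $h\chi$.

For $y\ne\0$, take a chain of distinct open animals from $\0$ to $y$. A shortest open chain, possibly empty, from a green vertex to the union of these animals uses none of them. Hence there are an animal $A$ and $u,v\in A$ such that the following events occur disjointly: $A$ is open, $\0\leftrightarrow u$, $v\leftrightarrow y$, and some vertex of $A$ is connected to a green vertex. By the BK inequality, the sum over $y\ne\0$ is at most
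\[
\alpha\chi^2\sum_{A\ni\0}\mu(A)|A|\min\{1,|A|h\chi\}\le C\chi^2(h\chi)^\eta.
\]
As $\chi\ge1$, the first claim follows. For the second take $h=1/n$.
\end{proof}

Finally, we compare the truncated two-point functions
\[
T^{\le m}_\alpha(x,y):=\P_\alpha(x\leftrightarrow y,\ |C(x)|\le m)
\]
at different intensities. Note that $|T_\alpha^{\le m}|\le m$.

\begin{lemma}\label{lem:transfer}
Let $0<\alpha\le\beta\le\ac$ and $\varepsilon>0$. There is $J<\infty$ such that for all $m\ge1$,
\[
T_\alpha^{\le m}\ge(\alpha/\beta)^m\,T_\beta^{\le m}
\qquad\text{and}\qquad
T_\beta^{\le Jm}\ge e^{-\varepsilon m}\,T_\alpha^{\le m}.
\]
\end{lemma}

\begin{proof}
Given the zoo at level $\beta$, its open animals are independently open at level $\alpha$, each with probability at least $\alpha/\beta$. A shortest chain in a cluster of at most $m$ vertices has at most $m$ animals. This proves the first inequality.

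By Lemma~\ref{lem:theta}, we can choose $J$ with $\P_\beta(|C(\0)|\le J)\ge e^{-\varepsilon}$. Condition on the cluster of $x$ at level $\alpha$ being a given block $\bB$ with $|\bB|\le m$. The animals that are open at level $\beta$ and do not belong to $\bB$ form a configuration which is stochastically dominated by a zoo at level $\beta$. By the Harris inequality, with probability at least $e^{-\varepsilon m}$ every vertex of $\bB$ has a cluster of size at most $J$ in this configuration. The union of these clusters is the cluster of $x$ at level $\beta$.
\end{proof}

\subsection{Concatenation of finite clusters}\label{sec:concat}

In this subsection all intensities lie in $[\as/2,\ac]$. For $x\in V(\bB)$, the probability that $\bC(x)=\bB$ equals
\[
w(\bB):=\prod_{A\in\bB}\big(e^{\alpha\mu(A)}-1\big)\;\exp\Big(-\alpha\sum_{A:\,A\cap V(\bB)\ne\varnothing}\mu(A)\Big).
\]
Fix $c\in(0,1)$ such that $(e^{\alpha\mu(A)}-1)e^{-\alpha\mu_0b}\ge c$ for all such $\alpha$ and all elementary $A$. The sum in the exponent is subadditive in the vertex set. So if a block $\bZ$ is the union of vertex-disjoint blocks $\bB_1,\dots,\bB_j$ and at most $t$ further elementary animals, then
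\begin{equation}\label{eq:glue}
w(\bZ)\ge c^t\prod_{i=1}^jw(\bB_i).
\end{equation}
In particular, the animals of a route of length $k$ form a block of weight at least $c^k$, and hence
\begin{equation}\label{eq:walk}
(cP)^k\le T_\alpha^{\le bk}.
\end{equation}

A \emph{piece} is a triple $(\bB,x,y)$ with $x,y\in V(\bB)$. We call $x$ its \emph{entrance} and $y$ its \emph{exit}. An animal of $\bB$ is \emph{pivotal} if its removal disconnects $x$ from $y$, and $\piv(\bB,x,y)$ is the number of pivotal animals. Removing an animal never removes vertices. The \emph{depth} of an animal $A\in\bB$ is the minimal length of a chain in $\bB$ that starts at $x$ and ends with $A$. We use the following facts.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Distinct pivotal animals have distinct depths. If two animals meet a common sub-block with $t$ vertices, their depths differ by at most $t$.
\item\label{P2} Let $e,e'$ be pivotal, with $e$ of smaller depth. After both are removed, the component of $x$ meets $e$ but not $e'$, and the component of $y$ meets $e'$ but not $e$.
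\end{enumerate}
Indeed, a shortest chain from $x$ to $y$ contains all pivotal animals, and its $j$-th animal has depth $j$. Two vertices of a block with $t$ vertices are joined by at most $t-1$ of its animals. This gives \ref{P1} and the positive statements in \ref{P2}. If the component of $x$ met $e'$, then $e$ could be avoided, and the same argument applies to $y$.

We will recognize the junctions of a concatenation by a rare pattern. Fix integers $1\le r\le k$ and put
\[
g(u,v):=(cP)^k(u,v)\big/T_\alpha^{\le bk}(u,v)\in[0,1],
\]
with $0/0:=0$. A \emph{marker} of a piece $(\bB,x,y)$ is a tuple $(e,e',u,v)$ such that:
\begin{itemize}
\item $e$ and $e'$ are pivotal elementary animals, and $e$ has smaller depth than $e'$;
\item after $e$ and $e'$ are removed, $u$ and $v$ lie in a common component $\bD$, which meets both $e$ and $e'$ and satisfies $|\bD|\le bk$;
\item $d(u,e)\le r$ and $d(v,e')\le r$.
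\end{itemize}
The \emph{load} $L(\bB,x,y)$ is the sum of $g(u,v)$ over all markers. It depends on $\alpha$, $r$ and $k$.

\begin{lemma}\label{lem:load}
\begin{enumerate}
\item\label{item:loadpiv} A given animal is the first entry of at most $Ck^3$ markers of a piece. In particular, $L\le Ck^3\piv$.
\item\label{item:loadnorm} There is a kernel $\Phi$ with $\|\Phi\|\le e^{C_1r}(c\rho)^k$ such that
\[
\E_\alpha\big[L(\bC(x),x,y)\1\{x\leftrightarrow y\}\big]\le(T_\alpha\Phi T_\alpha)(x,y).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Part a).} Given $e$, there are at most $bk$ choices of $e'$ by \ref{P1}. There are then at most $b$ choices of $\bD$ and $(bk)^2$ choices of $(u,v)$.

\emph{Part b).} Suppose that $(e,e',u,v)$ is a marker of $(\bC(x),x,y)$, and close $e$ and $e'$. By \ref{P2}, the clusters of $x$, $u$ and $y$ are now distinct. The first meets $e$, the third meets $e'$, and the second contains $v$ and has at most $bk$ vertices. Closing two elementary animals changes probabilities by a bounded factor. Conditioning on the cluster of $u$ and applying the BK inequality in its complement, we see that the probability of the marker is at most
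\[
C\,T_\alpha^{\le bk}(u,v)\sum_{z\in e,\,z'\in e'}T_\alpha(x,z)T_\alpha(z',y).
\]
Multiply by $g(u,v)$ and sum. This gives the claim with $\Phi=CB(cP)^kB$, where $B(z,u):=\1\{d(z,u)\le r+1\}$ has norm at most $e^{Cr}$.
\end{proof}

An \emph{ensemble} is an invariant function $f$ from pieces to $[0,1]$. Its kernel and its mass are
\[
K_f(x,y):=\sum_{\bB:\,x,y\in V(\bB)}w(\bB)f(\bB,x,y)\le1,\qquad |f|:=|K_f|.
\]
Every kernel $K\le T_\alpha^{\le m}$ is the kernel of the ensemble $\1\{|\bB|\le m\}K(x,y)/T_\alpha^{\le m}(x,y)$. For $\sigma\in(0,1]$, we call $f$ \emph{$\sigma$-dense} if there is an invariant function $\psi$ of blocks with
\[
f(\bB,x,y)\le\psi(\bB)\qquad\text{and}\qquad|f|\ge\sigma\,\E_\alpha\big[\psi(\bC(\0))|C(\0)|\big].
\]
Thus, up to a factor $\sigma$, the entrance and the exit are uniform vertices of the block.

The following proposition is our main tool. It resembles the Kraft--McMillan inequality for codes: if concatenations of pieces can be decoded with little ambiguity, then the pieces have small total mass. Here $c^k$ is the cost of appending a marker, and $1+\ell$ measures the ambiguity.

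\begin{proposition}\label{prop:kraft}
There is $C_0<\infty$ with the following property. Fix $\alpha_*\in[\as,\ac]$. Consider a sequence of parameters $(\alpha,n,r,k,\sigma,\ell)$ and ensembles $f$, with the index suppressed, such that $\alpha\le\alpha_*$, $\ell\ge0$ and
\begin{equation}\label{eq:regime}
\alpha\to\alpha_*,\qquad n\to\infty,\qquad1\le r\le k=O(\log n),\qquad\rho^r(\log n)^2/\sigma\to0.
\end{equation}
Suppose that $f$ is $\sigma$-dense and vanishes unless $|\bB|\le n$ and $L(\bB,x,y)\le\ell$. Then
\[
c^k|f|\le(1+\ell)\,e^{C_0r}\,n^{o(1)}.
\]
\end{proposition}

\begin{proof}
The constant $C_0$ is determined in Step 3 and does not depend on the sequence. If the claim fails, then for some $\gamma>0$ and along a subsequence,
\begin{equation}\label{eq:gain}
c^k|f|\ge(1+\ell)\,e^{C_0r}\,n^\gamma.
\end{equation}
In particular $|f|\ge n^\gamma$.

Call $s\in\mathbb R$ \emph{attainable} if there is $\lambda<\infty$ such that for all large $R$ some kernel $K$ satisfies
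\begin{equation}\label{eq:attain}
K\le T_{\alpha_*}^{\le\lambda R},\qquad|K|\ge e^{-sR},\qquad\|K\|\le e^{-R}|K|.
\end{equation}
By \eqref{eq:walk}, every $s>\log c/\log\rho$ is attainable. No negative $s$ is attainable, since $|K|\le\lambda R$. We will reach a contradiction by showing that $s-\gamma/5$ is attainable whenever $s$ is.

\smallskip
\emph{Step 1: Random strings.} Let $s$ be attainable and put $R:=3\log n$. Multiply the kernel in \eqref{eq:attain} by $(\alpha/\alpha_*)^{\lambda R}=n^{-o(1)}$. By Lemma~\ref{lem:transfer}, this gives a kernel, again called $K$, with
\begin{equation}\label{eq:spacer}
K\le T_\alpha^{\le\lambda R},\qquad|K|\ge e^{-sR}n^{-o(1)},\qquad\|K\|\le n^{-3}|K|.
\end{equation}
Put $m:=\max\{bk,\lambda R\}=O(\log n)$. We may assume that $m\le n$.

Sampling from an ensemble $f'$ at $x$ means choosing the piece $(\bB,x,y)$ with probability $w(\bB)f'(\bB,x,y)/|f'|$. We use three kinds of pieces. A \emph{main piece} is sampled from $f$. A \emph{marker piece} is sampled from $\1\{|\bB|\le bk\}g(x,y)$, which has kernel $(cP)^k$ and mass $c^k$. A \emph{spacer} is sampled from the ensemble of $K$. We also use random routes of length $r$. A route has entrance $x_0$ and exit $x_r$, and its vertex set is the union of its animals.

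For $N\ge1$, a \emph{string} is a sequence of $6N-1$ elements obtained by repeating the period
\[
\text{main piece, route, marker piece, route, spacer, route}
\]
$N$ times and omitting the last route. Each element is sampled afresh at the exit of the previous one. The transition kernels from entrance to exit are
\[
K_f/|f|,\quad P^r,\quad P^k,\quad P^r,\quad K/|K|,\quad P^r.
\]
They all have mass one. Main pieces have at most $n$ vertices, and all other elements have at most $m$.

A string is \emph{good} if any two non-consecutive elements have disjoint vertex sets. Let $G_N(x,y)$ be the probability that the string started at $x$ is good and ends at $y$. This kernel is bounded by the product of all the transition kernels, so
\begin{equation}\label{eq:Gnorm}
\|G_N\|\le e^{-RN}.
\end{equation}

\smallskip
\emph{Step 2: The probability of a good string.} We claim that for large $n$ and all $N$,
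\begin{equation}\label{eq:Gmass}
|G_N|\ge2^{-6N}.
\end{equation}
Let $U,U'$ be the vertex sets of two non-consecutive elements, in this order, and let $Q$ be the product of the transition kernels strictly between them. Define
\begin{align*}
F(y,z)&:=\sum_x\P(z\in U\text{ and the exit of $U$ is }y\mid\text{its entrance is }x),\\
F'(x,z)&:=\P(z\in U'\mid\text{its entrance is }x).
\end{align*}
By \eqref{eq:mtp}, we have $|F|=\E|U|$, $|F'|=\E|U'|$ and
\[
\P(U\cap U'\ne\varnothing)\le\E|U\cap U'|=\tr(QF'F^{\mathsf T}).
\]
We bound this trace in three ways.
\begin{enumerate}[label=(\roman*)]
\item It is always at most $|F||F'|\|Q\|$.
\item If $U$ belongs to a main piece, it is at most $|F'|\|Q\|/\sigma$. Indeed, $F\le F_\varphi/|f|$ with $\varphi(\bB)=\psi(\bB)|\bB|$, and $F_\varphi$ is symmetric, so Lemma~\ref{lem:escape} applies. In the same way, the trace is at most $|F|\|Q\|/\sigma$ if $U'$ belongs to a main piece.
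\item If a main piece lies strictly between the two elements, it is at most $|F||F'|/|f|$. Indeed, the entries of $K_f/|f|$ are at most $1/|f|$, and the remaining factors have total mass $|F||F'|$.
\end{enumerate}

Suppose that the positions of the two elements differ by $j\ge2$. If there is a spacer strictly between them, there are at least $\max\{1,\lfloor(j-1)/6\rfloor\}$ such spacers. By (i) and \eqref{eq:spacer}, the intersection probability is then at most $n^{2-3\max\{1,\lfloor(j-1)/6\rfloor\}}$.

Otherwise $j\le6$, and there is at most one main piece among the two elements and those between them. If it lies strictly between them, (iii) gives the bound $m^2n^{-\gamma}$. If not, $Q$ contains a factor $P^r$ or $P^k$, and (i) or (ii) gives the bound $m^2\rho^r/\sigma$.

Let $\varepsilon_j$ be the largest intersection probability for positions differing by $j$. These bounds and \eqref{eq:regime} show that $\sum_{j\ge2}2^j\varepsilon_j\le1/2$ for large $n$.

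We finish with an induction familiar from the Lov\'asz local lemma. Let $z_t$ be the probability that the first $t$ elements contain no intersecting non-consecutive pair, with $z_0=1$. By invariance, the event that elements $t+1-j$ and $t+1$ intersect is independent of the first $t-j$ elements. Hence
\[
z_{t+1}\ge z_t-\sum_{j=2}^t\varepsilon_jz_{t-j}.
\]
If $z_{i+1}\ge z_i/2$ for all $i<t$, then $z_{t-j}\le2^jz_t$, and so $z_{t+1}\ge z_t/2$. This proves \eqref{eq:Gmass}.

\smallskip
\emph{Step 3: Gluing and decoding.} We next show that
\begin{equation}\label{eq:decode}
\Lambda^NG_N\le T_\alpha^{\le N(n+5m)},\qquad\text{where }\Lambda:=\frac{c^k|f||K|}{(1+\ell)\,m^5e^{C_0r}}.
\end{equation}
Take a good string from $x$ to $y$. Shorten the routes of its $i$-th period as follows.
\begin{itemize}
\item Stop the first route at its first animal $e_i$ that meets the marker piece.
\item Start the second route at its last animal $e_i'$ that meets the marker piece.
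\item For $i<N$, start the third route at its last animal $e_i''$ that meets the spacer.
\end{itemize}
The pieces and the shortened routes together form a block $\bZ$ with $|\bZ|\le N(n+5m)$. The shortened routes next to a main piece still contain its entrance and its exit, respectively.

The animal $e_i$ is pivotal in $(\bZ,x,y)$. Indeed, by goodness and the choice of $e_i$, the part of the construction before $e_i$ and the part after it are vertex-disjoint. Since $e_i$ meets both parts, it is an animal of neither. The same argument applies to $e_i'$ and $e_i''$. Removing $e_i$ and $e_i'$ leaves the $i$-th marker piece as a component. Hence, if $u_i$ and $v_i$ are the entrance and the exit of that piece, $(e_i,e_i',u_i,v_i)$ is a marker of $(\bZ,x,y)$.

By \eqref{eq:glue}, and since ensembles and route probabilities are at most one,
\begin{equation}\label{eq:onestring}
\big(c^k|f||K|\big)^N\,\P(\text{the given string})\le c^{-3rN}\,w(\bZ)\prod_{i=1}^Ng(u_i,v_i).
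\end{equation}
To sum over the strings that produce the same block, we first show that
\begin{equation}\label{eq:totalload}
L(\bZ,x,y)\le N(\ell+Cm^4).
\end{equation}
Let $\mathbf S_i$ be the block formed by the shortened routes, the marker piece and the spacer of period $i$. It has at most $5m$ vertices. Consider a marker $(e,e',u,v)$ of $(\bZ,x,y)$, with component $\bD$.

Suppose first that $e\cup e'\cup V(\bD)$ meets some $\mathbf S_i$. By \ref{P1}, the depths of $e$ and $e_i$ differ by at most $Cm$. This leaves at most $CmN$ possibilities for $e$. By Lemma~\ref{lem:load}~\ref{item:loadpiv}, these markers contribute at most $Cm^4N$ to the load.

Otherwise $e$, $e'$ and $\bD$ lie in a single main piece $(\bB,x',y')$, and neither $e$ nor $e'$ belongs to a shortened route. After their removal from $\bZ$, the vertex $x$ is thus still connected to $x'$, and $y'$ to $y$. It follows that $e$ and $e'$ are pivotal in $(\bB,x',y')$. They occur there in the same order, since otherwise the component of $x$ would meet $e'$, contrary to \ref{P2}. Moreover, $\bD$ is a component of $\bB$ without $e$ and $e'$. So $(e,e',u,v)$ is a marker of the main piece. These markers contribute at most $N\ell$, which proves \eqref{eq:totalload}.

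Given $(\bZ,x,y)$, a good string producing it is determined by the following data.
\begin{itemize}
\item The set of the $N$ markers $(e_i,e_i',u_i,v_i)$. Their order is that of the depths of the $e_i$.
\item The animals $e_i''$, with at most $Cm$ choices each by \ref{P1}.
\item The full routes. Each uses one of the known animals $e_i,e_i',e_i''$, which leaves at most $e^{Cr}$ choices for each.
\item The route animals that belong to $\bZ$ but to no piece, with at most $2^r$ choices for each route.
\end{itemize}
Indeed, the routes together with $x$ and $y$ determine all entrances and exits. After the animals in the last item are removed, each piece is the component of its entrance. The sum of $\prod_ig(u_i,v_i)$ over these strings is therefore at most
\[
\frac{L(\bZ,x,y)^N}{N!}\big(Cm\,e^{Cr}\big)^N\le\big((1+\ell)\,m^5e^{Cr}\big)^N,
\]
where we used \eqref{eq:totalload} and $N!\ge(N/e)^N$. Summing \eqref{eq:onestring} over strings and then over $\bZ$ gives \eqref{eq:decode}, with a constant $C_0$ that depends only on the graph and the zoo.

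\smallskip
\emph{Step 4: The improved kernel.} By \eqref{eq:gain} and \eqref{eq:spacer},
\[
\Lambda\ge n^{\gamma-o(1)}e^{-sR}=e^{-(s-\gamma/3+o(1))R}.
\]
Now fix one member of the sequence, so far out that \eqref{eq:Gmass} holds, $R>5$, and
\[
\Lambda/(64e)\ge e^{-(s-\gamma/4)(R-5)}.
\]
From here on only $N$ varies. Apply Lemma~\ref{lem:transfer} with $\beta=\alpha_*$ and $\varepsilon=1/(n+5m)$. By \eqref{eq:Gnorm}, \eqref{eq:Gmass} and \eqref{eq:decode}, the kernels $K_N:=(\Lambda/e)^NG_N$ satisfy
\[
K_N\le T_{\alpha_*}^{\le JN(n+5m)},\qquad|K_N|\ge e^{-(s-\gamma/4)(R-5)N},\qquad\|K_N\|\le e^{-(R-5)N}|K_N|.
\]
For large $R'$, the choice $N=\lceil R'/(R-5)\rceil$ gives \eqref{eq:attain} with $R'$ in place of $R$, with $s-\gamma/5$ in place of $s$, and with a new constant $\lambda$. So $s-\gamma/5$ is attainable, as required.
\end{proof}

\subsection{Sharpness and the growth of the susceptibility}\label{sec:sharp}

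In the first application we bound the load by the number of pivotal animals. Proposition~\ref{prop:kraft} then says that typical connections have many pivotal animals when the susceptibility is large. As in \cite{AB87}, we use an external field $h>0$ to truncate the cluster size. For $\alpha\le\ac$ define
\begin{align*}
M(\alpha,h)&:=\E_\alpha\big[1-e^{-h|C(\0)|}\big],\\
X(\alpha,h)&:=\partial_hM(\alpha,h)=\E_\alpha\big[|C(\0)|e^{-h|C(\0)|}\big],\\
Y(\alpha,h)&:=\E_\alpha\Big[e^{-h|C(\0)|}\sum_{y\in C(\0)}\piv(\bC(\0),\0,y)\Big].
\end{align*}
Note that $hX\le M$.

\begin{lemma}\label{lem:russo}
For every $h>0$ and almost every $\alpha<\ac$, we have $hY(\alpha,h)\le C\,\partial_\alpha M(\alpha,h)$. For almost every $\alpha<\as$, we have $Y(\alpha,0)\le C\chi'(\alpha)$.
\end{lemma}

\begin{proof}
Let $C^A$ be the cluster of $\0$ after the animal $A$ is closed. Then
\[
\sum_{y\in C(\0)}\piv(\bC(\0),\0,y)=\sum_A\big(|C(\0)|-|C^A|\big).
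\]
Uniformly in $A$ and $\alpha\le\ac$, we have $p_A\le C\,\partial_\alpha p_A$. Raise the intensities of only finitely many animals, apply Russo's formula, and let the finite family increase. By monotonicity this gives, at every point of differentiability,
\[
C\,\partial_\alpha M\ge\sum_A\E_\alpha\big[e^{-h|C^A|}-e^{-h|C(\0)|}\big]\ge hY.
\]
The same argument applied to $|C(\0)|$ proves the second claim.
\end{proof}

\begin{lemma}\label{lem:XY}
Let $\alpha_*\in[\as,\ac]$. Along any sequence with $\alpha\le\alpha_*$, $\alpha\to\alpha_*$ and $h\to0$,
\[
X^2\le h^{-o(1)}(X+Y).
\]
\end{lemma}

\begin{proof}
Take $n=\lceil h^{-2}\rceil$, $r=k=\lceil\sqrt{\log n}\,\rceil$, $\psi(\bB)=e^{-h|\bB|}$ and
\[
f(\bB,x,y):=\psi(\bB)\,\1\{|\bB|\le n,\ \piv(\bB,x,y)\le4Y/X\}.
\]
Without the indicator, this ensemble has mass $X$. The first restriction removes mass at most $\sup_{t>n}te^{-ht}=o(1)$. The second removes at most $X/4$, by Markov's inequality. Since $X\ge e^{-h}\P_\alpha(|C(\0)|=1)$ is bounded below, eventually $|f|\ge X/2$, and $f$ is $1/2$-dense. By Lemma~\ref{lem:load}~\ref{item:loadpiv}, we may take $\ell=Ck^3Y/X$. Proposition~\ref{prop:kraft} now gives $X\le h^{-o(1)}(1+Y/X)$.
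\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We already know that $0<\as\le\ac<\infty$ and $\theta(\ac)=0$. Lemma~\ref{lem:size} shows that for $\alpha<\as$ close to $\as$,
\begin{equation}\label{eq:Xlower}
X(\alpha,h)\ge\chi(\alpha)/2\qquad\text{when }h=\chi(\alpha)^{-4/\eta}.
\end{equation}
By \eqref{eq:chilower} and the continuity of $\chi$, every small $h$ arises in this way. Since $M\ge hX$ and $M$ is increasing in $\alpha$, there is $h_0\in(0,1)$ such that
\begin{equation}\label{eq:Mlower}
M(\alpha,h)\ge h^{1-\eta/4}/2\qquad(\as\le\alpha\le\ac,\ h\le h_0).
\end{equation}

Suppose that $\as<\ac$. By Lemma~\ref{lem:russo} and \eqref{eq:Mlower},
\[
\int_{\as}^{\ac}\frac{hY}{M}\,\mathrm d\alpha\le C\log\frac{M(\ac,h)}{M(\as,h)}\le C\log(2/h).
\]
By Tonelli's theorem, there is therefore some $\alpha\in(\as,\ac)$ with
\begin{equation}\label{eq:integrable}
\int_0^{h_0}h^{\eta/16}\Big(1+\frac{hY}M\Big)\frac{\mathrm dh}h<\infty.
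\end{equation}
Apply Lemma~\ref{lem:XY} at this fixed intensity, with $\alpha_*=\alpha$. For small $h$,
\[
\Big(\frac{hX}M\Big)^2\le h^{-\eta/8}\,\frac hM\Big(\frac{hX}M+\frac{hY}M\Big)\le2h^{\eta/8}\Big(1+\frac{hY}M\Big).
\]
Taking square roots and using \eqref{eq:integrable}, we find that $\partial_h\log M=X/M$ is integrable at $h=0$. Hence $\theta(\alpha)=\lim_{h\downarrow0}M(\alpha,h)>0$, contrary to $\alpha<\ac$. Thus $\as=\ac$.

Now let $\alpha\uparrow\ac$ and take $h=\chi(\alpha)^{-4/\eta}$. Lemma~\ref{lem:XY} and \eqref{eq:Xlower} give
\[
Y(\alpha,0)\ge Y(\alpha,h)\ge\chi(\alpha)^{2-o(1)}.
\]
Fix $\varepsilon\in(0,1)$. By Lemma~\ref{lem:russo}, we have $\chi'\ge\chi^{2-\varepsilon}$ almost everywhere in a left neighborhood of $\ac$. Integrating from $\alpha$ to $\ac$ yields
\[
\chi(\alpha)^{-(1-\varepsilon)}\ge(1-\varepsilon)(\ac-\alpha).
\]
Together with \eqref{eq:chilower}, this completes the proof.
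\end{proof}

\subsection{Proof of non-uniqueness}\label{sec:bounded}

In the second application we take $k$ of order $\log\chi$. Appending a marker costs $c^k$. By Lemma~\ref{lem:load}~\ref{item:loadnorm}, however, markers affect the operator norm only at the much smaller rate $(c\rho)^k$. If $\|T_\alpha\|$ were nearly as large as $\chi(\alpha)$, the connections of small load would therefore have more mass than Proposition~\ref{prop:kraft} permits.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Part a).} Suppose that $\|T_{\ac}\|=\infty$. We let $\alpha\uparrow\ac$ and write $\chi=\chi(\alpha)$. Lemma~\ref{lem:sprinkle} and Theorem~\ref{thm:sharp} give
\begin{equation}\label{eq:normlarge}
\chi\ge\|T_\alpha\|\ge\frac1{C_*(\ac-\alpha)}=\chi^{1-o(1)}.
\end{equation}
Put $a:=\log\rho/\log(c\rho)>0$, and fix $\delta>0$ so small that
\[
\delta\log\frac1{c\rho}<1\qquad\text{and}\qquad(C_0+C_1)\delta<a.
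\]
Let $n:=\lceil\chi^{4/\eta}\rceil$ and $r:=\lceil\delta\log\chi\rceil$, and let $k$ be the smallest integer with
\begin{equation}\label{eq:k}
e^{C_1r}(c\rho)^k\chi\le1/4.
\end{equation}
Then $r\le k=O(\log n)$ eventually, and $\rho^{-k}\ge\chi^a$. By the minimality of $k$,
\begin{equation}\label{eq:ck}
c^k\chi\ge\frac{c\rho}4\,\rho^{-k}e^{-C_1r}\ge\chi^{a-C_1\delta-o(1)}.
\end{equation}

Consider the ensemble
\[
f(\bB,x,y):=\1\{|\bB|\le n,\ L(\bB,x,y)\le1\}.
\]
Since $1\le f+\1\{|\bB|>n\}+L$, Lemma~\ref{lem:load}~\ref{item:loadnorm} shows that
\[
T_\alpha\le K_f+\big(T_\alpha-T_\alpha^{\le n}\big)+T_\alpha\Phi T_\alpha.
\]
The second term has mass at most $C/\chi$ by Lemma~\ref{lem:size}. The third has norm at most $\|T_\alpha\|/4$ by \eqref{eq:k}. Hence eventually
\[
|f|\ge\|K_f\|\ge\|T_\alpha\|/2=\chi^{1-o(1)},
\]
where we used \eqref{eq:normlarge}. Taking $\psi=1$, we see that $f$ is $\sigma$-dense with $\sigma=|f|/\chi=\chi^{-o(1)}$. As $\rho^r$ decays like a power of $\chi$, the conditions \eqref{eq:regime} hold with $\alpha_*=\ac$. Proposition~\ref{prop:kraft} with $\ell=1$ gives
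\[
c^k\chi\le\chi^{C_0\delta+o(1)}.
\]
This contradicts \eqref{eq:ck}, by the choice of $\delta$. Thus $\|T_{\ac}\|<\infty$.

For $q\in(1,2)$, put $t:=2/q-1<1$. The Riesz--Thorin theorem and Theorem~\ref{thm:sharp} give
\[
\|T_\alpha\|_q\le\chi(\alpha)^t\|T_{\ac}\|^{1-t}=o\big((\ac-\alpha)^{-1}\big)\qquad\text{as }\alpha\uparrow\ac.
\]
So $\|T_{\ac}\|_q<\infty$ by Lemma~\ref{lem:sprinkle}. The case $q>2$ follows by duality, since $T_{\ac}$ is symmetric.

\emph{Part b).} By part \ref{item:bounded} and Lemma~\ref{lem:sprinkle},
\[
\alpha_{2\to2}\ge\ac+\frac1{C_*\|T_{\ac}\|}>\ac.
\]
Any finite family of animals can be moved off itself by an element of $\Gamma$. The zoo is therefore ergodic, and the number $N_\infty$ of infinite clusters is almost surely constant. If $1\le N_\infty<\infty$ at level $\alpha$, then the Cauchy--Schwarz inequality gives, for every finite $S\subset V$,
\[
\langle\1_S,T_\alpha\1_S\rangle\ge\frac1{N_\infty}\,\E_\alpha\Big[\big|\{x\in S:|C(x)|=\infty\}\big|^2\Big]\ge\frac{\theta(\alpha)^2}{N_\infty}|S|^2.
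\]
Hence $\|T_\alpha\|=\infty$ in this case, which shows that $\alpha_{2\to2}\le\au$. For $\alpha\in(\ac,\alpha_{2\to2})$ we have $N_\infty\ge1$ and $\|T_\alpha\|<\infty$, so $N_\infty=\infty$.
\end{proof}

\end{document}
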